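\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HN}{\mathbb{H}^N}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The CR Yamabe problem of arbitrary order under the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\bf Abstract} {\small We prove that the CR Yamabe equation of any real order $0<2k<Q$ has a positive solution on every closed strictly pseudoconvex CR manifold, provided that its linear part satisfies the weak maximum principle. No assumption is made on the dimension, the curvature, the mass or the lower order terms. For $0<k<1$ this solves the fractional CR Yamabe problem for every sign of the Yamabe constant, under the usual spectral condition on the filling. We also give a local condition which forces the existence of infinitely many positive solutions, without any symmetry.}

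\section{Introduction and statement of the results}

Let $(M,\theta)$ be a closed, connected, strictly pseudoconvex pseudohermitian manifold of dimension $2N+1\geq3$. Put $Q=2N+2$ and fix a real number $k$ with $0<2k<Q$. We study the equation
\begin{equation}\label{main}
Pu=u^{p^*-1},\qquad u>0\ \text{ on }M,\qquad p^*=\frac{2Q}{Q-2k},
\end{equation}
whose solutions are critical points of $\frac12\int_M uPu-\frac1{p^*}\int_M|u|^{p^*}$. The operator $P$ is always \emph{admissible}. By this we mean a real, formally self-adjoint, classical Heisenberg pseudodifferential operator of order $2k$, whose principal symbol at each point is that of the intertwining operator $\mathcal L_{2k}$ of the Heisenberg group.

The main examples are the CR covariant operators $P_{2k}^\theta$. For integer $k$ these are the operators of Gover and Graham \cite{GG}. For non-integer $k$ they are the scattering operators of asymptotically complex hyperbolic fillings of $M$ \cite{GS,HPT,FGMT}. In both cases \eqref{main} says that the contact form $u^{4/(Q-2k)}\theta$ has constant positive $Q$-curvature of order $2k$.

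For $k=1$ this is the CR Yamabe problem. Jerison and Lee \cite{JL1,JL2,JL3} solved it by minimization when $N\geq2$ and $M$ is not spherical. Gamara and Yacoub \cite{Ga,GY} treated the other cases by the barycenter method of Bahri and Coron \cite{BC}. Minimizers need not exist \cite{CMY}.

The fractional problem was formulated by Frank, Gonz\'alez, Monticelli and Tan \cite{FGMT}. The existence results for $k\neq1$ that we know of concern the sphere. There Frank and Lieb \cite{FL} found the minimizers, and Liu and Wang \cite{LW} studied prescribed curvature. Guidi, Maalaoui and Martino \cite{GMM} described the Palais-Smale sequences and used symmetries to obtain infinitely many solutions, with no sign constraint. In Riemannian geometry, the analogous problems have been solved under conditions on the order, the dimension or the local geometry; see \cite{GQ,NSS} and the references therein.

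Our main result covers all orders and all manifolds.

\begin{theorem}\label{thm1}
Let $0<2k<Q$, and let $P$ be an admissible operator satisfying the weak maximum principle
\begin{equation}\label{MP}
u\in C^\infty(M),\quad Pu\geq0\quad\Longrightarrow\quad u\geq0 .
\end{equation}
Then \eqref{main} has a smooth positive solution.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[i)] If $P^\theta_{2k}$ satisfies \eqref{MP}, then $\theta$ is conformal to a contact form of constant positive $Q$-curvature of order $2k$.
\item[ii)] Let $0<k<1$, and let $M$ bound a complex manifold with an asymptotically complex hyperbolic metric as in \cite{HPT,FGMT}. Normalize its Laplacian $\Delta_+\geq0$ so that the essential spectrum starts at $(N+1)^2/4$, and assume that
\[
\inf\operatorname{spec}\Delta_+>\tfrac14\big((N+1)^2-k^2\big).
\]
Then $\theta$ is conformal to a contact form of constant fractional $Q$-curvature of order $2k$.
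\end{itemize}
\end{corollary}

The condition in ii) is the counterpart of the one used in \cite{GQ}. For $k=1$, Theorem \ref{thm1} gives a single proof of the positive case of the CR Yamabe problem, and it applies to $-\Delta_b+h$ for every smooth $h$ for which this operator is coercive.

In Lemma \ref{approx} we show that a corrected bubble with center $x$ and size $\delta$ has normalized energy
\[
1+\sum_{1\leq j\leq (Q-2k)/2}\beta_j(x)\,\delta^j+o\big(\delta^{(Q-2k)/2}\big).
\]
The continuous functions $\beta_j$ are determined by the singularity of the Green kernel of $P$. The classical approach requires computing the first nonzero one and proving that it is negative somewhere. We never compute them, because the opposite sign also produces solutions.

\begin{theorem}\label{thm2}
Let $P$ be as in Theorem \ref{thm1}. Suppose that some $\beta_j$ is not identically zero, and that the first such function is positive at some point. Then \eqref{main} has infinitely many smooth positive solutions.
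\end{theorem}

In Section 3 we prove that Palais-Smale sequences lose energy in integer amounts. This requires the classification of the positive finite energy solutions on the Heisenberg group, which we prove in the Appendix, starting from an idea of Liao and Zhou \cite{LZ}. Section 4 contains the energy estimates.

Theorem \ref{thm2} is proved in Section 5. We sweep out $M$ by horizontal curves and place a large prime number of bubbles on them. A Borsuk-Ulam theorem for configuration spaces \cite{CL,BLZ} shows that this family must cross an energy barrier. Its use is inspired by the equipartition theorems of \cite{KHA}. For Riemannian solutions with many bubbles along a circle, in the presence of symmetry, see \cite{CWY}. In Section 6 we treat the case in which all the $\beta_j$ vanish by a version of the argument of \cite{BC}, and we complete the proofs.

\section{Definitions and notation}

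We set
\[
\lambda=Q-2k,\qquad p=p^*-1,\qquad q=\frac{2Q}{Q+2k}=1+\frac1p,\qquad r=\frac Q{2k},
\]
so that $2/q=1+1/r$. We put $J=\lfloor\lambda/2\rfloor$ and fix $\sigma$ with $\lambda/2<\sigma<\min\{\lambda,J+1\}$.

On the Heisenberg group $\HN$ we write $|\xi|$ for the Kor\'anyi norm, $\la\xi\ra=1+|\xi|$, and $\delta\xi$ for the dilation of $\xi$ by $\delta>0$. The inverse of $\mathcal L_{2k}$ has kernel $K(\xi,\eta)=c|\eta^{-1}\xi|^{-\lambda}$ \cite{BFM}. We multiply $\mathcal L_{2k}$ and $P$ by one positive constant, so that the sharp inequality of Frank and Lieb reads
\begin{equation}\label{HLS}
\int_{\HN}f\,Kf\leq\|f\|_q^2 .
\end{equation}
We use the following facts from \cite{FL}.
\begin{itemize}
\item The nonnegative extremals of norm one are the translates and norm-preserving dilates of
$\omega(z,t)=c\,((1+|z|^2)^2+t^2)^{-(Q+2k)/4}$, and $K\omega=\omega^{1/p}$.
\item Up to these symmetries, normalized maximizing sequences are precompact in $L^q$.
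\item The Cayley transform sends $d\pi=\omega^qd\xi$ to the uniform probability measure on $S^{2N+1}$. It sends $\mathsf K_0h=\omega^{-1/p}K(\omega h)$ to the operator with kernel $c|1-\la\zeta,\zeta'\ra|^{-\lambda/2}$. This operator equals $1$ on constants and $1/p$ on the span $\Z$ of the $Q$ real coordinate functions. On the orthogonal complement of these in $L^2(\pi)$ it has norm $\nu<1/p$.
\end{itemize}

On $M$ we use the volume form of $\theta$, the Carnot-Carath\'eodory distance $d$ and its balls $B_\delta(x)$. For every $x\in M$ and every unitary frame of the contact plane at $x$ there is a chart $\Theta_x$, defined on a fixed ball of $\HN$, with the following properties. It sends $0$ to $x$ and the standard frame to the given one, and it pulls $\theta$ back to the standard contact form. These charts can be chosen smooth in the frame and $U(N)$-equivariant: apply Moser's proof of the Darboux theorem to the exponential image of the contact plane, and then use the Reeb flow. We omit the frame from the notation.

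From now on $P$ is admissible and satisfies \eqref{MP}. Its principal symbol is invertible and \eqref{MP} makes it injective. Hence it has an inverse $G$, which is a classical Heisenberg operator of order $-2k$ \cite{BG,Po}. The kernel of $G$ is symmetric and satisfies $0\leq G(x,y)\leq Cd(x,y)^{-\lambda}$. By the kernel expansion in \cite{BG,Po}, in a Darboux chart it equals
\[
\sum_{0\leq j<\lambda}G_j(\xi,\eta^{-1}\xi)+O\big(1+\big|\log|\eta^{-1}\xi|\big|\big).
\]
Here $G_j$ is homogeneous of degree $j-\lambda$ in its second variable and smooth where that variable is nonzero. In the chart $\Theta_x$ we have $G_0(0,\eta^{-1}\xi)=K(\xi,\eta)$. Taylor expansion in the first variable gives, uniformly in $x$,
\begin{equation}\label{kernel}
G(\Theta_x\xi,\Theta_x\eta)=K(\xi,\eta)\Big(1+\sum_{j=1}^J\alpha_j(x;\xi,\eta)+O\big((|\xi|+|\eta|)^\sigma\big)\Big).
\end{equation}
Each $\alpha_j$ is homogeneous of degree $j$ in $(\xi,\eta)$, and $\alpha_j/(|\xi|+|\eta|)^j$ depends continuously on the frame in the supremum norm. We fix $\rho>0$ so small that the last factor in \eqref{kernel} lies in $[\frac12,2]$ for $|\xi|,|\eta|\leq\rho$.

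By \emph{rescaling at $(x,\delta)$} we mean using the variable $y=\Theta_x(\delta\xi)$, $|\xi|<\rho/\delta$. We replace $f\in L^q(M)$ by $\delta^{Q/q}f(y)$ and $u\in L^{p^*}(M)$ by $\delta^{\lambda/2}u(y)$, and extend both by zero. The rescaled kernel is $\delta^\lambda G$. The opposite operation, followed by extension by zero to $M$, is called \emph{transplanting}.

We work with the dual unknown $f=Pu$. On $X=\{f\in L^q(M):f\geq0,\ f\neq0\}$ we define
\[
I(f)=\int_Mf\,Gf,\qquad \Y(f)=\bigg(\frac{\|f\|_q^2}{I(f)}\bigg)^r,\qquad \mu_f=\frac{f^q\,dv}{\|f\|_q^q}.
\]
Since $G:L^q\to L^{p^*}$ is bounded, $\inf\Y>0$. The Dirac mass at $x$ is denoted by $[x]$. Weak convergence of probability measures is metrized by the bounded Lipschitz norm $\|\cdot\|_{BL}$.

If $f\in X$ and $f=(Gf)^p$, then $u=Gf$ is a smooth solution of \eqref{main}. Indeed, let $p^*<s<\infty$. For large $A$ the map $v\mapsto G(1_{\{u>A\}}u^{p-1}v)$ is a contraction of both $L^{p^*}$ and $L^s$, while $G(1_{\{u\leq A\}}u^p)$ is bounded. Thus $u\in L^s$ for all finite $s$, and $u$ is continuous. Its zero set is open because $G>0$ near the diagonal, so $u>0$. Smoothness follows by bootstrap.

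\section{Classification of the Palais-Smale sequences}

We start with the limit equation.

\begin{proposition}\label{liouville}
Every nonzero, nonnegative $f\in L^q(\HN)$ with $f=(Kf)^p$ is obtained from $\omega$ by a translation and a norm-preserving dilation. In particular $\int f^q=1$.
\end{proposition}

The proof is in the Appendix. Next we define a flow on $X$. Set
\[
\mathcal Tf=\frac{I(f)}{\int(Gf)^{p+1}}\,(Gf)^p .
\]
This map is locally Lipschitz, and $\|\mathcal Tf\|_q\leq\|f\|_q$. The equation $\dot f=\mathcal Tf-f$ preserves nonnegativity. It also preserves $I$, because $\int(\mathcal Tf-f)Gf=0$. The same identity gives
\[
\frac d{ds}\,\frac1q\int f^q=-\int\big(f^{1/p}-(\mathcal Tf)^{1/p}\big)(f-\mathcal Tf).
\]
We obtain a global semiflow $\Psi_s$ on $X$. By H\"older's inequality,
\begin{equation}\label{decay}
\frac d{ds}\log\Y(f)\leq-c\,\frac{\|f-\mathcal Tf\|_q^2}{\|f\|_q^2}.
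\end{equation}

We call $f_n\in X$ a (PS) sequence at level $c$ if $\Y(f_n)\to c$ and $\|f_n-\mathcal Tf_n\|_q/\|f_n\|_q\to0$. By \eqref{decay}, $\inf\Y$ is a (PS) level. Moreover, if $[c_1,c_2]$ contains no (PS) level, then
\begin{equation}\label{deform}
\Psi_T\{\Y\leq c_2\}\subset\{\Y<c_1\}\qquad\text{for some }T>0.
\end{equation}

\begin{proposition}\label{PS}
Let $f_n$ be a (PS) sequence at level $c$. There are $f_\infty\in X\cup\{0\}$ with $f_\infty=(Gf_\infty)^p$, an integer $m\geq0$ and points $x_1,\dots,x_m$, not necessarily distinct, such that along a subsequence
\[
c\,\mu_{f_n}\rightharpoonup f_\infty^q\,dv+\sum_{i=1}^m[x_i].
\]
In particular $c=\int f_\infty^q+m$.
\end{proposition}

\begin{proof}
Call a bounded sequence in $L^q$, of any sign, an \emph{almost solution} if $f_n-(Gf_n)_+^p\to0$ in $L^q$. Multiply the given $f_n$ by constants so that $I(f_n)=\int(Gf_n)^{p+1}$. Their norms are then bounded above and below, they form an almost solution, and $\int f_n^q\to c$.

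We use the Brezis-Lieb lemma \cite{BL} and its standard variant: if $v_n\to v$ a.e. and $v_n$ is bounded in $L^{p+1}$, then $(v_n)_+^p-v_+^p-(v_n-v)_+^p\to0$ in $L^q$. We pass to subsequences freely.

The operator $G:L^q\to L^1$ is compact. Hence $Gf_n$ and $f_n$ converge a.e., and the limit $f_\infty$ solves the equation. The sequence $f_n'=f_n-f_\infty$ is an almost solution and tends to zero in $L^1$. Also $f_n^q-f_\infty^q-|f_n'|^q\to0$ in $L^1$.

Suppose that $\|f_n'\|_q$ stays away from zero, and put
\[
\|f\|_*=\sup_{x,\delta}\ \delta^{-\lambda/2}\int_{B_\delta(x)}|f|.
\]
Splitting the kernel at distance $\delta$ gives $|Gf|\leq C(\delta^{2k}\mathsf Mf+\delta^{-\lambda/2}\|f\|_*)$, where $\mathsf M$ is the maximal operator. Optimizing in $\delta$, as in Hedberg's proof of the Sobolev inequality, we get
\[
\|Gf\|_{p^*}\leq C\|f\|_q^{1/p}\|f\|_*^{1-1/p}.
\]
So there are $x_n$ and $\delta_n$ for which $\delta_n^{-\lambda/2}\int_{B_{\delta_n}(x_n)}|f_n'|$ is bounded below. Necessarily $\delta_n\to0$, and we may assume $x_n\to x_1$.

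Rescale at $(x_n,\delta_n)$, and let $\tilde f$ be the weak limit of $f_n'$. On a fixed ball, the part of the rescaled $Gf'_n$ generated outside $\{|\eta|<R\}$ is $O(R^{-\lambda/2})$. By \eqref{kernel} and local compactness, $Gf_n'\to K\tilde f$ in $L^1_{loc}$. Therefore $f_n'\to\tilde f=(K\tilde f)^p_+$ a.e. and in $L^1_{loc}$, and $\tilde f\neq0$. By Proposition \ref{liouville}, $\tilde f$ is a bubble.

Let $g_n$ be the transplant of $\tilde f$. Dominated convergence in the chart, and the bound $Gg_n=O(\delta_n^{\lambda/2})$ outside it, give $Gg_n-g_n^{1/p}\to0$ in $L^{p^*}(M)$. Apply the Brezis-Lieb statements in the rescaled variables. They show that $f_n''=f_n'-g_n$ is an almost solution tending to zero in $L^1$, and that $(|f_n'|^q-|f_n''|^q)\,dv\rightharpoonup[x_1]$.

Each repetition of this step lowers the limit of $\int|f_n'|^q$ by one. After finitely many steps the remainder tends to zero in $L^q$.
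\end{proof}

We also need a form of the concentration-compactness inequality of P.-L. Lions.

\begin{lemma}\label{lions}
If $f_n\in X$, $\|f_n\|_q=1$, $\|f_n\|_1\to0$ and $\mu_{f_n}\rightharpoonup\mu$, then
$\limsup I(f_n)\leq\sum_{x\in M}\mu(\{x\})^{2/q}$.
\end{lemma}

\begin{proof}
Partition $M$ into finitely many small sets $A$ with $\mu(\partial A)=0$. The interaction between two different sets tends to zero. Indeed, $f_n$ has small $L^q$ norm near their boundaries, and elsewhere the kernel between the two sets is bounded. By \eqref{HLS} and \eqref{kernel}, $\limsup I(f_n)\leq(1+\e)\sum_A\mu(A)^{2/q}$, where $\e\to0$ with the mesh. Now let the mesh tend to zero.
\end{proof}

\section{Energy estimates for the bubbles}

All estimates in this section are for small $\delta$ and are uniform in $x$.

\begin{lemma}\label{approx}
After decreasing $\rho$, there is a continuous family $g=g_{x,\delta}\in X$ with the following properties. The function $g$ is the transplant of $\omega(1+h)$, where $|h|\leq\min\{\frac12,C\delta\la\xi\ra\}$ for $|\xi|<\rho/\delta$. On this set
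\begin{equation}\label{eqg}
Gg=g^{1/p}+\omega^{1/p}\Big(\phi+O\big((\delta\la\xi\ra)^\sigma\big)\Big),\qquad \phi\in\Z,\quad\|\phi\|=O(\delta),
\end{equation}
and on the rest of $M$ we have $Gg=O(\delta^{\lambda/2})$. Moreover, there are continuous functions $\beta_j$ on $M$ such that
\begin{equation}\label{expansion}
I(g)=\int g^q+O(\delta^\sigma),\qquad \Y(g)=1+\sum_{j=1}^J\beta_j(x)\delta^j+O(\delta^\sigma).
\end{equation}
\end{lemma}

\begin{proof}
Let $L^\infty_s$ be the space of functions bounded by a multiple of $\la\xi\ra^s$. Splitting the integral into the regions $|\eta|\leq\frac12|\xi|$, $|\eta|\geq2|\xi|$ and the rest, we find
\begin{equation}\label{conv}
\int K(\xi,\eta)\,\omega(\eta)\la\eta\ra^sd\eta\leq C\omega(\xi)^{1/p}\la\xi\ra^{(s-k)_+},\qquad0\leq s<Q.
\end{equation}
Thus $\mathsf K_jh=\omega^{-1/p}\int K\alpha_j\,\omega h\,d\eta$ maps $L^\infty_s$ to $L^\infty_{s+j}$ when $s+j<Q$. Also, a power of $\mathsf K_0$ maps $L^\infty_s$ into $L^\infty$, where $\mathsf K_0$ is compact because its kernel on the sphere is weakly singular. By the Fredholm alternative, $\mathsf K_0-1/p$ is invertible on $L_s^\infty\cap\Z^\perp$, orthogonality being taken with respect to $\pi$.

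Put $h=\sum_{j=1}^J\delta^jh_j$. The coefficient of $\delta^j$ in the formal expansion of
\[
\Big(\sum_{i=0}^J\delta^i\mathsf K_i\Big)(1+h)-(1+h)^{1/p}
\]
is $(\mathsf K_0-1/p)h_j$ plus an element of $L^\infty_j$ determined by $h_1,\dots,h_{j-1}$. For $1\le j\le J$ there is therefore a unique $h_j\in L^\infty_j\cap\Z^\perp$ for which this coefficient is an element $\phi_j$ of $\Z$. Set $\phi=\sum\delta^j\phi_j$, and decrease $\rho$ so that $|h|\leq\frac12$ for $|\xi|<\rho/\delta$. By uniqueness, $g$ does not depend on the frame. It is continuous in $(x,\delta)$.

Three errors arise when we compute $Gg$: the remainder in \eqref{kernel}, the terms of order greater than $J$, and the truncation at $|\eta|=\rho/\delta$. Each is bounded by $C\delta^\sigma\int K\omega\,(\la\xi\ra+\la\eta\ra)^\sigma d\eta$. For the last one we use $(\delta|\eta|)^j\leq C(\delta|\eta|)^\sigma$ for $j\leq J$ and $|\eta|\geq\rho/\delta$. Together with \eqref{conv} and Taylor's formula, this proves \eqref{eqg}. The bound outside the support follows from $\|g\|_{L^1(M)}=O(\delta^{\lambda/2})$, since $g=O(\delta^{Q/q})$ near the boundary of its support.

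We have $\int\la\xi\ra^\sigma d\pi<\infty$. Hence $\int g^q$ is a polynomial in $\delta$ of degree at most $J$, with constant term one, up to $O(\delta^\sigma)$. Integrating \eqref{eqg} against $g$ and using $1+h\perp\phi$, we get the first formula in \eqref{expansion}. It implies $\Y(g)=\int g^q+O(\delta^\sigma)$, which gives the second.
\end{proof}

Since $\sigma>\lambda/2=Q/p^*$, the error term in \eqref{eqg} has $L^{p^*}$ norm $O(\delta^{\lambda/2})$. Consequently,
\begin{equation}\label{residual}
\Big|\int_Mw\,Gg\Big|\leq C\delta^{\lambda/2}\|w\|_q
\end{equation}
whenever $w\in L^q(M)$ satisfies
\begin{equation}\label{orth}
\int_Mg^{1/p}w=0,\qquad\int_{|\xi|<\rho/\delta}w\,\omega^{1/p}\zeta\,d\xi=0\quad\text{for all }\zeta\in\Z.
\end{equation}

To estimate sums of bubbles we use the functional $\mathcal E(f)=\int_{\{f>0\}}(f/Gf)^r$. H\"older's inequality, applied to $f^q=(fGf)^{q/2}(f/Gf)^{q/2}$, gives $\Y\leq\mathcal E$. We put
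\[
F(\delta)=\sup_{x\in M}\big(\mathcal E(g_{x,\delta})-1\big)_+ .
\]

\begin{lemma}\label{cost}
We have $F(\delta)=O(\delta^{\min\{1,\sigma\}})$. If $\inf\Y\geq1$ and all the $\beta_j$ vanish identically, then $F(\delta)=O(\delta^\sigma)$.
\end{lemma}

\begin{proof}
On the support of $g$ write $Gg=(1+e)g^{1/p}$. The function $1+e$ is bounded above and below by positive constants, and $\int g^qe=O(\delta^\sigma)$ by \eqref{expansion}. Hence, by \eqref{eqg},
\[
\mathcal E(g)=\int g^q(1+e)^{-r}=\Y(g)+O(\|\phi\|^2+\delta^\sigma).
\]
This proves the first statement.

Also by \eqref{eqg}, $\int g^qe\phi\geq c\|\phi\|^2-C\delta^\sigma$. Expanding the numerator and the denominator of $\Y$, we obtain for $0<t<1$
\[
\Y\big(g(1+t\phi)\big)\leq\Y(g)-(ct-Ct^2)\|\phi\|^2+C\delta^\sigma.
\]
Under the additional hypotheses, a fixed small $t$ gives $\|\phi\|^2=O(\delta^\sigma)$.
\end{proof}

Let $\Delta^{m-1}$ be the standard simplex and $\Omega_m=M^m\times\Delta^{m-1}$. Define
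\[
\Phi_\delta:\Omega_m\to X,\qquad\Phi_\delta(x,t)=\sum_{i=1}^mt_i\,g_{x_i,\delta}.
\]
The map $\Phi_\delta$ is invariant under the symmetric group $\Sym_m$. Since $M$ is oriented and of odd dimension, a transposition reverses the orientation of both factors. So $\Sym_m$ \emph{preserves the orientation} of $\Omega_m$.

Fix $\rho_1>0$ such that $G\geq c\,d^{-\lambda}$ where $d<3\rho_1$. Put $\e_{ij}=(1+d(x_i,x_j)/\delta)^{-\lambda}$ if $d(x_i,x_j)<\rho_1$, and $\e_{ij}=0$ otherwise. The convexity argument in the next lemma goes back to \cite{BC}.

\begin{lemma}\label{sum}
There is $c>0$, independent of $m$ and $\delta$, such that
\begin{equation}\label{gain}
\Y(\Phi_\delta(x,t))\leq m+mF(\delta)-c\min\Big\{1,\sum_{i<j}\e_{ij}\Big\}.
\end{equation}
Moreover, fix $m$. Along any sequence with $\delta\to0$ and $\liminf\Y(\Phi_\delta(x,t))\geq m$, we have $\|\mu_{\Phi_\delta(x,t)}-\frac1m\sum[x_i]\|_{BL}\to0$.
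\end{lemma}

\begin{proof}
By symmetry and continuity we may assume $0<t_1\leq\dots\leq t_m$. Put
\[
u_i=Gg_{x_i,\delta},\qquad V_i=\frac{g_{x_i,\delta}}{u_i},\qquad \vartheta_i=\frac{t_iu_i}{\sum_jt_ju_j},
\]
with the convention $0/0=0$. Then $\Phi_\delta/G\Phi_\delta=\sum\vartheta_iV_i$. By convexity,
\[
\mathcal E(\Phi_\delta)\leq\sum_i\int\vartheta_iV_i^r\leq m+mF(\delta)-\sum_i\int(1-\vartheta_i)V_i^r.
\]
On $B_\delta(x_i)$ we have $u_i\leq C\delta^{-\lambda/2}$ and $u_j\geq c\delta^{-\lambda/2}\e_{ij}$. Hence $1-\vartheta_i\geq c\min\{1,\sum_{j>i}\e_{ij}\}$ there. Since $\int_{B_\delta(x_i)}V_i^r\geq c$, we obtain \eqref{gain}.

In the second statement, \eqref{gain} forces $d(x_i,x_j)/\delta\to\infty$ for $i\neq j$. So, up to $o(1)$ in $L^q$, the bubbles have disjoint supports. It follows that $\int\Phi_\delta^q=\sum t_i^q+o(1)$ and $I(\Phi_\delta)\geq\sum t_i^2+o(1)$. Now $(\sum t_i^q)^{2/q}\leq m^{1/r}\sum t_i^2$, with equality only for equal weights. Thus $t_i\to1/m$, and the claim follows.
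\end{proof}

\begin{lemma}\label{stab}
Let $1\leq j\leq J$. Suppose that $\beta_i\equiv0$ for $i<j$ and that $\beta_j(x_0)>0$. Let $f_n\in X$ satisfy $\|f_n\|_q=1$, $\mu_{f_n}\rightharpoonup[x_0]$ and $I(f_n)\to1$. Then $I(f_n)<1$ for large $n$, and for every neighborhood $V$ of $x_0$,
\[
\|f_n\|_1^2+\|f_n\|^2_{L^q(M\setminus V)}=o\big(1-I(f_n)\big).
\]
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. In the chart $\Theta_{x_0}$ the sequence is maximizing for \eqref{HLS}. So it is $o(1)$-close in $L^q$ to a bubble with center $\xi_n\to0$ and size $\delta_n\to0$.

We first adjust these parameters. Let $x=\Theta_{x_0}(\xi_n\cdot\delta_n\xi')$ and $\delta=s\delta_n$, and use a smooth local frame. The transition maps between our charts preserve the contact form and tend smoothly to the identity. Hence the rescaling of $f_n$ at $(x,\delta)$ converges in $L^q$ to $\omega^{\xi',s}(\xi)=s^{Q/q}\omega(\xi'\cdot s\xi)$, locally uniformly in $(\xi',s)$.

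The derivatives of $\omega^{\xi',s}$ with respect to the $Q$ parameters at $(0,1)$ span $\omega\Z$. So the $Q$ moments $\int\omega^{\xi',s}\omega^{1/p}\zeta$ have a nondegenerate zero at $(0,1)$. For each $(x,\delta)$, choose $t>0$ so that $w=tf_n-g_{x,\delta}$ satisfies the first condition in \eqref{orth}. By Brouwer degree, there are $(\xi',s)\to(0,1)$ for which all of \eqref{orth} holds. With these parameters, $t\to1$ and $\|w\|_q\to0$.

Write $f=tf_n=g+w$ and
\[
R=\frac1q\int(f^q-g^q)=\int\Big(\frac{f^q-g^q}q-g^{q-1}w\Big)\geq c\int w^2(f+g)^{q-2}.
\]
By H\"older's inequality, for every measurable set $A$,
\begin{equation}\label{holder}
\|w\|_{L^q(A)}^2\leq CR\,\|f+g\|_{L^q(A)}^{2-q}.
\end{equation}
In the rescaled variables let
\[
A_n=\{|\xi|\leq1/\e_n,\ |f-\omega|+|g-\omega|\leq\e_n\omega\},
\]
where $\e_n\to0$ so slowly that $\pi(A_n)\to1$ and $\delta/\e_n\to0$. Put $w'=w1_{A_n}=\omega v$ and $w''=w-w'$. By \eqref{holder}, $\|w'\|_q^2=O(R)$ and $\|w''\|_q^2=o(R)$.

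Taylor's formula on $A_n$ gives $\int v^2d\pi\leq(2p+o(1))R$. By \eqref{orth}, the projections of $v$ on the constants and on $\Z$ are $o(\sqrt R)$. On $A_n\times A_n$ the rescaled kernel is $(1+o(1))K$. Therefore
\[
I(w)=\int v\,\mathsf K_0v\,d\pi+o(R)\leq(2p\nu+o(1))R.
\]
On the other hand $\|f\|_q^2=\|g\|_q^2+(2+o(1))R$. Since $p\nu<1$, formulas \eqref{residual} and \eqref{expansion} give
\[
\|f\|_q^2-I(f)\geq\|g\|_q^2-I(g)+cR-C\delta^\lambda\geq c'(\delta^j+R).
\]

Finally, $w'$ is supported in a set shrinking to $x_0$. Thus
\[
\|f\|_1^2+\|f\|_{L^q(M\setminus V)}^2\leq C\delta^\lambda+o(R).
\]
As $j<\lambda$, the lemma follows.
\end{proof}

\section{Existence of infinitely many solutions}

In this section we assume the hypotheses of Theorem \ref{thm2}. In particular $J\geq1$, so $F(\delta)\leq C_0\delta$ for a constant $C_0>0$. We identify with $\R^{2N+1}$ a coordinate neighborhood on which the first nonzero $\beta_j$ is positive.

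\begin{lemma}\label{sweep}
There are continuous maps $\Pi:M\to\R^{2N}$ and $\gamma:M\to M$, with $\gamma$ homotopic to the identity, and a number $L$ with the following property. Each set $\gamma(\Pi^{-1}(y))$ is covered by at most $L$ horizontal curves of length at most $L$.
\end{lemma}

\begin{proof}
Take a fine triangulation of $M$. Let $\Pi$ be affine on simplices, with the images of the vertices in general position. It is then injective on each $2N$-simplex. In a top-dimensional simplex its fibers are parallel segments, possibly reduced to points. They meet the boundary only at their endpoints, and these endpoints depend continuously on the fiber.

In $\HN$, join $0$ to $(z,t)$ by the straight segment to $(z,0)$, followed by the horizontal lift of a circle in the $z_1$-direction with the appropriate signed area. By left translation we get a horizontal path between any two points. It depends continuously on them, and its length is at most a constant times their distance.

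Choose a Darboux chart around each top simplex. Let $\gamma$ map each of the above segments, by its affine parameter, onto the horizontal path with the same endpoints. Then $\gamma$ is continuous and fixes the $2N$-skeleton. It is uniformly close to the identity, hence homotopic to it.
\end{proof}

Let $m$ be an odd prime, and let $W=\{y\in\R^m:\sum y_i=0\}$. Write $\operatorname{Conf}_m$ for the space of ordered $m$-tuples of distinct points. We use the following theorem (\cite{CL}, \cite[Section 6]{BLZ}): for $d\geq2$, the classifying map induces an injection
\[
H^i(B\mathbb Z_m;\mathbb F_m)\longrightarrow H^i(\operatorname{Conf}_m(\R^d)/\mathbb Z_m;\mathbb F_m)\qquad\text{for }i\leq(d-1)(m-1).
\]
As a representation of $\mathbb Z_m$, the space $W^{2N}=W\otimes\C^N$ is a sum of nontrivial complex characters. So its Euler class in $H^{2N(m-1)}(B\mathbb Z_m;\mathbb F_m)$ is nonzero. By the theorem, the bundle associated with $W^{2N}$ has nonzero Euler class over $\operatorname{Conf}_m(\R^{2N+1})/\mathbb Z_m$, and hence over the quotient by $\Sym_m$. We can therefore fix a compact $\Sym_m$-invariant polyhedron $\mathcal C\subset\operatorname{Conf}_m(\R^{2N+1})$ such that
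\begin{equation}\label{euler}
e(W^{2N})\neq0\quad\text{in }H^{2N(m-1)}(\mathcal C/\Sym_m;\mathbb F_m).
\end{equation}

For $\kappa\in\mathcal C$, let $D_i$ be the Euclidean ball with center $\kappa_i$ and a fixed radius, so small that the doubled balls are always disjoint. Let $D_i'$ be the concentric ball of half the radius. Define continuous functions of $(f,\kappa)\in X\times\mathcal C$ by
\[
\mathsf m_i=\mu_f(D_i),\qquad\mathsf c_i=\int_{D_i}(y-\kappa_i)\,d\mu_f(y),\qquad\tau=\Big\|\mu_f-\frac1m\sum[\kappa_i]\Big\|_{BL}.
\]
We call $(f,\kappa)$ \emph{balanced} if $\mathsf m_1=\dots=\mathsf m_m$ and all the $\mathsf c_i$ vanish.

\begin{lemma}\label{barrier}
For every small $\tau_1>0$ there is $\e>0$ such that balanced pairs satisfy
\[
\tau\leq\tau_1\ \Longrightarrow\ \Y(f)>m,\qquad\qquad\tau=\tau_1\ \Longrightarrow\ \Y(f)\geq m+\e .
\]
\end{lemma}

\begin{proof}
We first show that balanced pairs with small $\tau$ satisfy
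\begin{equation}\label{lower}
\Y(f)\geq m+\|f\|_1^2/\|f\|_q^2 .
\end{equation}
Suppose that this fails along a sequence with $\tau\to0$ and $\kappa$ convergent. Write $f=f^0+\sum_{i=1}^m f^i$ with $f^i=f1_{D_i}$, and normalize so that $\|f^i\|_q=1$ for $i\geq1$. Then $\|f^0\|_q\to0$ and $\|f\|_1\to0$. Hence $I(f)=\sum I(f^i)+o(1)$, and
\[
\Y(f)=\big(m+\|f^0\|_q^q\big)^{1+r}I(f)^{-r}\leq m+o(1).
\]
By Lemma \ref{lions}, $\limsup I(f^i)\leq1$. So $I(f^i)\to1$ for every $i\geq1$, and Lemma \ref{stab} applies.

Let $D=\sum(1-I(f^i))>0$. For distinct $i,j\geq1$,
\begin{align*}
\int f^iGf^j&\leq C\|f^i\|_1\|f^j\|_1=o(D),\\
\int f^iGf^0&\leq C\big(\|f^i\|_1+\|f^i\|_{L^q(M\setminus D_i')}\big)\|f^0\|_q\leq o(D)+\|f^0\|_q^2 .
\end{align*}
Also $I(f^0)\leq C\|f^0\|_q^2$. Since $q<2$, we obtain $\Y(f)\geq m+c(D+\|f^0\|_q^q)$. But $\|f\|_1^2=o(D+\|f^0\|_q^q)$. This contradiction proves \eqref{lower}, and with it the first implication.

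Take $\tau_1$ so small that, in addition, $\tau\le\tau_1$ forces each $D_i'$ to have mass greater than $1/(2m)$, and the complement of $\bigcup D_i'$ to have mass less than $1/(2m)$.

Suppose that $\Y(f)\to m$ along a sequence of balanced pairs with $\tau=\tau_1$ and $\|f\|_q=1$. By \eqref{lower}, $\|f\|_1\to0$. We may assume that $\kappa$ converges and that $\mu_f\rightharpoonup\mu$. Since $\mathsf m_i\le1/m$, every atom of $\mu$ has mass at most $1/m$. Lemma \ref{lions} gives $m^{-1/r}\leq\sum\mu(\{x\})^{1+1/r}$. So $\mu$ consists of $m$ atoms of mass $1/m$, one in each $D_i'$. The conditions $\mathsf c_i=0$ place these atoms at the points $\kappa_i$. This contradicts $\tau=\tau_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We claim that for every large prime $m$ there is a (PS) level in
\[
(m,\ m+C_0m^{-1/\lambda}].
\]
By Proposition \ref{PS}, the claim gives solutions for which the fractional part of $\int f^q$ is positive and arbitrarily small. This proves the theorem.

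Suppose that the claim fails for a large prime $m$, and put $\delta_1=m^{-1-1/\lambda}$. For $\delta\leq\delta_1$, Lemma \ref{sum} gives
\[
\Y\circ\Phi_\delta\leq m+C_0m^{-1/\lambda}.
\]
Let $\Omega^\circ=\operatorname{Conf}_m(M)\times\operatorname{int}\Delta^{m-1}$. Outside $\Omega^\circ$ there are at most $m-1$ distinct bubbles, so $\Y\circ\Phi_\delta<m$ there.

If $\Pi(x_1)=\dots=\Pi(x_m)$, the points $\gamma(x_i)$ lie on at most $m/2$ horizontal arcs of length at most $C/m$. So at least $m/2$ pairs of them satisfy $\e_{ij}\geq c(m\delta_1)^\lambda=c/m$ at scale $\delta_1$. By \eqref{gain}, for large $m$,
\begin{equation}\label{end}
\Pi(x_1)=\dots=\Pi(x_m)\quad\Longrightarrow\quad\Y\big(\Phi_{\delta_1}(\gamma(x),t)\big)<m .
\end{equation}

Take $\tau_1$ and $\e<C_0m^{-1/\lambda}$ as in Lemma \ref{barrier} and its proof. By \eqref{deform}, some $\Psi_T$ maps $\{\Y\leq m+C_0m^{-1/\lambda}\}$ into $\{\Y<m+\e\}$. Let $\delta_0<\delta_1$ be very small, with $mF(\delta_0)<\e$. We define an $\Sym_m$-invariant homotopy $H_s:\Omega_m\to X$, $0\leq s\leq1$, starting at $H_0=\Phi_{\delta_0}$, in two stages:
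\begin{itemize}
\item deform the centers from $x_i$ to $\gamma(x_i)$, while applying the flow for a time increasing from $0$ to $T$;
\item in $\Psi_T\Phi_\delta(\gamma(x),t)$, increase $\delta$ from $\delta_0$ to $\delta_1$.
\end{itemize}
Throughout the homotopy $\Y\circ H_s<m+\e$.

Let $Y$ be the compact set of all $(\kappa,x,t,s)\in\mathcal C\times\Omega_m\times[0,1]$ such that the $\Pi(x_i)$ are equal, the pair $(H_s(x,t),\kappa)$ is balanced, and $\tau\leq\tau_1$. By Lemma \ref{barrier}, on $Y$ we have $\tau<\tau_1$ and $\Y\circ H_s>m$. The second inequality gives $(x,t)\in\Omega^\circ$ and, by \eqref{end}, $s\neq1$.

Consider $\mathcal B=(\mathcal C/\Sym_m)\times(\Omega^\circ/\Sym_m)$. Its second factor is an oriented manifold of dimension $mQ-1$. We use two vector bundles over $\mathcal B$:
\begin{itemize}
\item $E_1$ is associated with $W^{2N}$ through the second factor;
\item $E_2$ is associated with $W\oplus(\R^{2N+1})^m$ through the first factor.
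\end{itemize}
Both are oriented, and $E_2$ has rank $mQ-1$. The deviations of the $\Pi(x_i)$ from their mean define a section of $E_1$. For each $s$, the deviations of the $\mathsf m_i$ from their mean, together with the $\mathsf c_i$, define a section of $E_2$.

The image of $Y$ is a compact and relatively open part of the common zero set in $\mathcal B\times[0,1]$. Pulling back the Thom class of $E_1\oplus E_2$ near it, we obtain a class in $H_c^*(\mathcal B\times[0,1];\mathbb F_m)$. Its restrictions $e_0,e_1\in H_c^*(\mathcal B;\mathbb F_m)$ to the two ends are equal, and $e_1=0$.

It remains to compute $e_0$. As $\delta_0\to0$, the measure $\mu_{H_0(x,t)}$ concentrates on $\{x_1,\dots,x_m\}$, uniformly in $(x,t)$. So $\tau\leq\tau_1$ implies, after relabeling, that $x_i$ is within $o(1)$ of $D_i'$. For such configurations,
\[
\mathsf m_i=\frac{t_i^q}{\sum_j t_j^q}+o(1),\qquad\mathsf c_i=\mathsf m_i\,(x_i-\kappa_i)+o(1).
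\]
Fix a small tube around the graph $\Gamma=\{x=\kappa,\ t_i=1/m\}$ on which $\tau<\tau_1$ for all small $\delta_0$. If $\delta_0$ is small enough, the zeros of the section of $E_2$ with $\tau\leq\tau_1$ lie inside this tube. On its boundary the section is homotopic, without zeros, to $(t_i-1/m,\ x_i-\kappa_i)_i$.

Thus $e_0$ is, up to sign, the product of $e(E_1)$ with the Thom class of $\Gamma$. Integration along $\Omega^\circ/\Sym_m$ sends it to $\pm e(W^{2N})$, which is nonzero by \eqref{euler}. This contradicts $e_0=e_1=0$ and proves the claim.
\end{proof}

\section{Existence of a positive solution}

\begin{lemma}\label{BClemma}
If $\inf\Y\geq1$ and all the $\beta_j$ vanish identically, then \eqref{main} has a solution. This includes the case $J=0$.
\end{lemma}

\begin{proof}
Suppose that there is no solution. By Proposition \ref{PS}, all (PS) levels are integers. Along a (PS) sequence at level $m$, the measures $\mu_f$ approach
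\[
\mathcal S_m=\Big\{\frac1m\sum[x_i]:x\in M^m\Big\}\cong M^m/\Sym_m.
\]
Put $X_m=\{\Y<m+\frac12\}$, so that $X_0=\emptyset$. We use singular homology with rational coefficients.

Let $\delta_1$ be small and $L=\lceil\delta_1^{-\lambda/2}\rceil$. Since $\sigma>\lambda/2$, Lemma \ref{cost} shows that $L\sup_{\delta\leq\delta_1}F(\delta)\to0$ as $\delta_1\to0$. Hence, for $1\le m\leq L$ and $\delta\leq\delta_1$, the map $\Phi_\delta$ sends $(\Omega_m,\partial\Omega_m)$ to $(X_m,X_{m-1})$. The class
\[
z_m=(\Phi_\delta)_*[\Omega_m]\in H_{mQ-1}(X_m,X_{m-1})
\]
does not depend on $\delta$.

Among any $L$ points of $M$, at least $cL^2$ pairs are at distance less than $\rho_1$. At scale $\delta_1$ this gives $\sum\e_{ij}\geq cL^2\delta_1^\lambda\geq c$. By \eqref{gain}, $\max_{\Omega_L}\Y\circ\Phi_{\delta_1}<L$ if $\delta_1$ is small. Then \eqref{deform} gives $z_L=0$. We shall reach a contradiction by proving that $z_1\neq0$, and that $z_m=0$ implies $z_{m-1}=0$ for $m\geq2$.

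Fix $m\le L$. The compact polyhedron $\mathcal S_m$ is a retract of an open neighborhood $\mathcal N$ in the space of probability measures. For small $\e>0$ consider the open sets
\[
X'=\{\Y<m+\e\},\qquad A=\{f\in X':\Y(\Psi_1f)<m-\e\},\qquad O=\{f\in X':\mu_f\in\mathcal N\}.
\]
By \eqref{decay}, normalized elements of $X'\setminus A$ are $o(1)$-close to a (PS) sequence at level $m$ as $\e\to0$. So $X'=A\cup O$ for small $\e$. The sets $X'$ and $A$ are invariant under the flow, which pushes $X_m$ into $X'$ and $A$ into $X_{m-1}$. Together with excision, this gives
\[
H_*(X_m,X_{m-1})\cong H_*(X',A)\cong H_*(O,O\cap A).
\]
Through the map $O\to\mathcal N\to\mathcal S_m$, the ring $H^*(\mathcal S_m)$ acts on this group by cap product.

This action is compatible with $\Phi_\delta$. Indeed, take $\e$ and then $\delta$ small, so that $\Phi_\delta(\Omega_m)\subset X'$. By the last part of Lemma \ref{sum}, on a neighborhood of $\Phi_\delta^{-1}(X'\setminus A)$ the segment from $\mu_{\Phi_\delta(x,t)}$ to $\frac1m\sum[x_i]$ lies in $\mathcal N$. By excision and naturality, $(\Phi_\delta)_*$ is therefore $H^*(\mathcal S_m)$-linear, where the action on $H_*(\Omega_m,\partial\Omega_m)$ comes from the map $(x,t)\mapsto\frac1m\sum[x_i]$.

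Let $o\in H^{2N+1}(M)$ be the orientation class, and let $o_i$ be its pullback by $x\mapsto x_i$. The class $\sum o_i$ is symmetric, so it comes from $H^*(\mathcal S_m;\mathbb Q)$. Suppose that $z_m=0$. Then $\sum_i(\Phi_\delta)_*(o_i\cap[\Omega_m])=0$. The $m$ terms are equal, since $\Sym_m$ preserves both $\Phi_\delta$ and $[\Omega_m]$. Hence, for a point $x_0\in M$,
\begin{equation}\label{slice}
(\Phi_\delta)_*[M^{m-1}\times\{x_0\}\times\Delta^{m-1}]=0.
\end{equation}

For $m=1$ the left side is the class of a point in $H_0(X_1)$, which is nonzero. So $z_1\neq0$.

For $m\geq2$, apply to \eqref{slice} the boundary map into $H_*(X_{m-1},X_{m-2})$. The face $t_m=0$ contributes $\pm z_{m-1}$. On a face $t_i=0$ with $i<m$, the map does not depend on $x_i$. It factors through a pair of smaller dimension and contributes zero. Thus $z_{m-1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
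If $\inf\Y<1$, Proposition \ref{PS} at the level $\inf\Y$ gives a solution. Suppose that $\inf\Y\geq1$. If all the $\beta_j$ vanish identically, we apply Lemma \ref{BClemma}. Otherwise the first nonzero $\beta_j$ is nonnegative by \eqref{expansion}. It is therefore positive somewhere, and Theorem \ref{thm2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The operators $P=P_{2k}^\theta$ are admissible \cite{GG,GS,HPT}. So i) follows from Theorem \ref{thm1} and conformal covariance.

For ii), put $s=(N+1+k)/2$ and let $\varrho$ be the defining function associated with $\theta$. Recall from \cite{HPT,FGMT} that each $u\in C^\infty(M)$ has an extension $U$ with $\Delta_+U=s(N+1-s)U$ and
\[
U=\varrho^{N+1-s}\big(u-c_k\varrho^kPu+o(\varrho^k)\big),\qquad c_k>0.
\]
If $u>0$, the negative part of $U$ has compact support, so it vanishes by the spectral hypothesis. By linearity, $u\geq0$ implies $U\geq0$. Consequently,
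\begin{equation}\label{touch}
u\geq0,\quad u(x)=0\quad\Longrightarrow\quad Pu(x)\leq0.
\end{equation}
Looking at a negative minimum, we see that $P+t$ satisfies \eqref{MP} for all large $t$. So $P$ has a lowest eigenvalue $\mu_1$. By the Neumann series, $(P+t)^{-1}$ preserves nonnegativity for every $t>-\mu_1$. If $\mu_1>0$, part i) applies.

Suppose that $\mu_1\leq0$. Letting $t\downarrow-\mu_1$ in $(t+\mu_1)(P+t)^{-1}$, we find a first eigenfunction $\varphi\geq0$. If $\varphi$ vanishes somewhere, take $x\in\partial\{\varphi>0\}$ and a nonzero smooth $\chi$, with $0\leq\chi\leq\varphi$, supported close to $x$ but away from it. The kernel of $P$ is negative near the diagonal, like that of $\mathcal L_{2k}$. So \eqref{touch} gives $0=P\varphi(x)\leq P\chi(x)<0$, which is absurd. Hence $\varphi>0$.

If $\mu_1=0$, then $\varphi$ gives a contact form of zero curvature. If $\mu_1<0$, then for small $\e$ the functions $\e\varphi$ and $\varphi/\e$ are a subsolution and a supersolution of $Pu=-u^p$. Monotone iteration with $(P+t)^{-1}$ gives a smooth positive solution between them.
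\end{proof}

\appendix
\section{Appendix}

We prove Proposition \ref{liouville}. For $k=1$ it is the theorem of Jerison and Lee \cite{JL2}. A statement for all orders appears in \cite{PV}, but a difficulty with the moving plane argument of that paper is pointed out in \cite{LZ}, and we do not use it.

We borrow two ideas that Liao and Zhou \cite{LZ} introduced for $k=1$. The first is to extend a solution nonlinearly to the complex ball, with plurisubharmonic logarithm. The second is to commute the solution operator with the complex Hessian. Below we construct such operators for every order, and conclude by a Perron-Frobenius argument.

Put $n=N+1$, $a=(n-k)/2$ and $b=(n+k)/2$, so that $p=b/a$. Let $\B\subset\C^n$ be the unit ball, with Lebesgue measure $dV$. Let $S=\partial\B$, with uniform probability measure $d\varsigma$. Set
\[
\varrho(z)=1-|z|^2,\qquad e_{s,c}(z)=|1-\la z,c\ra|^{-2s},\qquad
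\mathcal Kf=c_0\int_Se_{a,\eta}\,f(\eta)\,d\varsigma(\eta),
\]
where $c_0=\Gamma(b)^2/(\Gamma(k)\Gamma(n))$. The operator $\mathcal K$ maps $C(S)$ to $C(\overline\B)$, and $\mathcal K1=1$ on $S$ by Gauss's summation formula.

After the Cayley transform and multiplication by a constant, $Kf$ becomes a solution $u\in L^{p^*}(S)$ of $u=\mathcal K(u^p)|_S$. It is continuous and positive, as in Section 2. We must show that $u$ is a multiple of $e_{a,c}$ for some $c\in\B$. Then $f$ is an extremal of \eqref{HLS}, and the equation forces $\|f\|_q=1$.

\medskip\noindent\emph{Step 1. Two positive operators.}
Let $(s)_l$ denote the rising factorial. Since $k+n=2b$, Frullani's formula gives
\[
\frac{(k)_l(n)_l}{(b)_l^2}=\exp\int_0^1(t^l-1)\,d\Lambda(t),\qquad d\Lambda=\frac{(t^{k/2}-t^{n/2})^2}{t(1-t)|\log t|}\,dt.
\]
The measure $\Lambda$ is finite. So these numbers are the moments of the product of the points of a Poisson process of intensity $\Lambda$. This product has a positive density on $(0,1)$ and an atom at $1$, whose mass is the limit $c_0$ of the moments. Multiplying it by two independent variables with density $bt^{b-1}$ replaces $(b)_l^2$ by $(b+1)_l^2$.

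We thus get rotation invariant probability measures $\nu_0,\nu_1$ on $\overline\B$ with
\[
\int|w|^{2l}d\nu_j=\frac{(k)_l(n)_l}{(b+j)_l^2},\qquad\text{and hence}\qquad
\int e_{b+j,c}\,d\nu_j=\sum_l\frac{(k)_l}{l!}|c|^{2l}=\varrho(c)^{-k}.
\]
Both $\nu_0-c_0\varsigma$ and $\nu_1$ have positive densities in $\B$ and no mass on $S$.

Let $\varphi_z$ be the involution of $\B$ exchanging $0$ and $z$. For $j=0,1$ define
\[
B_jF(z)=\varrho(z)^k\int F(\varphi_zw)\,e_{b+j,z}(w)\,d\nu_j(w).
\]
By \cite[Theorem 2.2.2]{Ru},
\[
|1-\la\varphi_zw,c\ra|\,|1-\la w,z\ra|=|1-\la w,\varphi_zc\ra|\,|1-\la z,c\ra|,\qquad
\varrho(\varphi_zc)=\varrho(z)\varrho(c)\,e_{1,c}(z).
\]
These identities yield
\begin{equation}\label{eigen}
B_je_{b+j,c}=\varrho(c)^{-k}e_{a+j,c},\qquad c\in\B.
\end{equation}
In particular $B_j1=1$. Differentiating at $c=0$, we see that $B_j$ preserves polynomials. So $B_j$ is a positive contraction of $C(\overline\B)$.

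The change of variables $v=\varphi_zw$ gives two more facts.
\begin{itemize}
\item We have $B_0F=\mathcal K(F|_S)+B^\circ F$, where $B^\circ$ comes from the density of $\nu_0$ in $\B$. For bounded $F$, the function $B^\circ F$ is continuous in $\B$. It tends to zero at $S$, because $B^\circ1=1-\mathcal K1$.
\item With respect to $\varrho\,dV$, the operator $B_1$ has the positive symmetric kernel
\[
\frac{e_{a,z}(v)}{\varrho(z)\varrho(v)}\,\frac{d\nu_1}{dV}(\varphi_zv).
\]
\end{itemize}

Finally, let $0<s\leq1$. By \cite[Proposition 1.4.10]{Ru}, $\varrho^{-s}$ is comparable to $\int e_{b+1,c}\,\varrho(c)^{k+1-s}dV(c)$. Applying \eqref{eigen}, and then the same proposition, we get
\begin{equation}\label{smoothing}
B_1(\varrho^{-s})\leq C\varrho^{-(s-k/2)_+}.
\end{equation}

\medskip\noindent\emph{Step 2. Commutation with the Hessian.}
For a function $F$ on $\B$ and $s>0$, put $\hat F(Z_0,Z')=|Z_0|^{-2s}F(Z'/Z_0)$. Let $D_sF$ be the matrix $(\partial_A\bar\partial_B\hat F)_{0\leq A,B\leq n}$ at $Z=(1,z)$. Then
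\[
D_se_{s,c}=s^2\,\mathbf c\,\mathbf c^*\,e_{s+1,c},\qquad\mathbf c=(1,-\bar c).
\]
By \eqref{eigen}, the identity
\begin{equation}\label{commute}
D_aB_0F=p^{-2}B_1D_bF
\end{equation}
holds for $F=e_{b,c}$. It follows for polynomials by differentiation at $c=0$, and for $F\in C^2(\overline\B)$ by approximation.

Let $\mathcal P$ be the class of positive $F\in C(\overline\B)$ with plurisubharmonic logarithm. For $F\in\mathcal P$, let $\psi$ and $\Omega$ be the complex gradient and the complex Hessian of $\log\hat F$ at $Z=(1,z)$. Then $\psi\in L^2_{loc}$, $\Omega$ is a nonnegative matrix of measures, and
\begin{equation}\label{chain}
D_sF=F(\Omega+\psi\psi^*)\geq0,\qquad\sum_AZ_A\psi_A=-s,\qquad\sum_AZ_A\Omega_{AB}=0 .
\end{equation}
Conversely, a positive $F\in C(\overline\B)$ with $D_sF\geq0$ belongs to $\mathcal P$. Indeed, $\hat F$ is then plurisubharmonic, and hence so is $e^{\operatorname{Re}h}F=\hat F(e^{-h/2s}(1,z))$ for every holomorphic $h$.

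We claim that \eqref{commute} holds for all $F\in\mathcal P$. First, $|D_bF|\leq C(F+\Delta F)$, and $\int\varrho\,\Delta F<\infty$ because $F$ is bounded and subharmonic. So $\varrho D_bF$ is a finite measure. By mollification, the weak form
\[
\int\chi\,\varrho\,D_aB_0F=p^{-2}\int(B_1\chi)\,\varrho\,D_bF,\qquad\chi\in C_c^\infty(\B),
\]
holds with $F$ replaced by $F_t(z)=F(tz)$, $t<1$. Now $\hat F_t(Z)=\hat F(Z_0,tZ')$ and $\varrho(z/t)\leq\varrho(z)$, so we can let $t\to1$ by dominated convergence. This proves the claim. It also shows that $B_0F\in\mathcal P$, and that $D_aB_0F$ is a function in $L^1(\varrho\,dV)$.

Write $\Box_sF=(D_sF)_{00}-\sum_{i\geq1}(D_sF)_{ii}$. Let $U\in\mathcal P$, and let $\psi,\Omega$ correspond to $U$ and $s=a$. By \eqref{chain},
\begin{equation}\label{traces}
\mathfrak t:=\sum_{i\geq1}\Omega_{ii}-\Omega_{00}\geq\varrho\sum_{i\geq1}\Omega_{ii}\geq0,\qquad
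\mathfrak n:=|\psi_0|^2-\sum_{i\geq1}|\psi_i|^2\leq\frac{a^2}\varrho,
\end{equation}
and $\Box_aU=U(\mathfrak n-\mathfrak t)$. Moreover,
\begin{equation}\label{power}
\begin{aligned}
p^{-2}D_b(U^p)&=U^{p-1}D_aU-(1-\tfrac1p)U^p\,\Omega,\\
p^{-2}\Box_b(U^p)&=U^{p-1}\Box_aU+(1-\tfrac1p)U^p\,\mathfrak t .
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 3. The nonlinear extension.}
Let $U_0=\mathcal K(u^p)$. Differentiating under the integral gives $D_aU_0\geq0$ and $\Box_aU_0=0$. Define
\[
U_{l+1}=B_0(U_l^p)=U_0+B^\circ(U_l^p).
\]
By \eqref{commute} and \eqref{power}, each $U_l$ lies in $\mathcal P$, equals $u$ on $S$, and satisfies $\Box_aU_l\geq0$. The sequence is increasing, and it is bounded by $\max u$ by the maximum principle. Its limit $U$ satisfies $U=U_0+B^\circ(U^p)$, so it is continuous on $\overline\B$. Thus
\[
U\in\mathcal P,\qquad U|_S=u,\qquad U=B_0(U^p),\qquad\Box_aU\geq0.
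\]

\medskip\noindent\emph{Step 4. Rigidity.}
The operator $\mathcal M\chi=B_1(U^{p-1}\chi)$ has a positive symmetric kernel with respect to $d\mathfrak m=U^{p-1}\varrho\,dV$. It is bounded on $L^1(\mathfrak m)$ and on $L^\infty$. Put $T=\operatorname{tr}D_aU$ and $\Sigma=\Box_aU$. Then $T\in L^1(\mathfrak m)$ and $T\geq U|\psi|^2>0$. By \eqref{traces}, $0\leq\Sigma\leq C/\varrho$. Formulas \eqref{commute} and \eqref{power} give
\[
T\leq\mathcal MT,\qquad\Sigma=\mathcal M\Sigma+\Xi,\qquad\text{where }\ \Xi=(1-\tfrac1p)B_1(U^p\mathfrak t)\geq0 .
\]
By \eqref{smoothing}, $\mathcal M^l\Sigma$ is bounded for some $l$. Therefore
\[
0\leq\int T\,\mathcal M^l\Xi\,d\mathfrak m=\int(T-\mathcal MT)\,\mathcal M^l\Sigma\,d\mathfrak m\leq0 .
\]
It follows that $\Xi=0$, so $\mathfrak t=0$, and $\Omega=0$ by \eqref{traces}.

Thus $\log U$ is pluriharmonic. Every entry of $D_aU=U\psi\psi^*$ is fixed by $\mathcal M$, and $\Sigma=\mathcal M^l\Sigma$ is bounded. At a maximum point of $\varrho^aU$ we have $\mathfrak n=a^2/\varrho>0$. So $\Sigma\not\equiv0$, and hence $\Sigma=\mathcal M\Sigma>0$ a.e.

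If a real $\chi\in L^1(\mathfrak m)$ is fixed by $\mathcal M$, then $|\chi|\leq\mathcal M|\chi|$. Integration against $\Sigma$ shows that equality holds, so $\chi$ does not change sign. Applying this to $\chi-t\Sigma$, with $t$ chosen to make the mean zero, we see that $\chi$ is a multiple of $\Sigma$.

Hence $U\psi\psi^*$ is $\Sigma$ times a constant matrix, and $\psi$ is everywhere proportional to a constant vector. Since $\mathfrak n>0$, this vector can be written as $(1,-\bar c)$ with $|c|<1$. The relation $\sum Z_A\psi_A=-a$ now gives
\[
\partial_i\log U=\frac{a\,\bar c_i}{1-\la z,c\ra}=\partial_i\log e_{a,c}.
\]
So $U$ is a constant multiple of $e_{a,c}$, and Proposition \ref{liouville} is proved. \qed

\begin{thebibliography}{99}\small

\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, \emph{Comm. Pure Appl. Math.} 41 (1988).

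\bibitem{BG} R. Beals, P. Greiner, \emph{Calculus on Heisenberg Manifolds}, Ann. of Math. Studies 119, Princeton, 1988.

\bibitem{BLZ} P. Blagojevi\'c, W. L\"uck, G. Ziegler, Equivariant topology of configuration spaces, \emph{J. Topol.} 8 (2015).

\bibitem{BFM} T. Branson, L. Fontana, C. Morpurgo, Moser-Trudinger and Beckner-Onofri's inequalities on the CR sphere, \emph{Ann. of Math.} 177 (2013).

\bibitem{BL} H. Brezis, E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, \emph{Proc. Amer. Math. Soc.} 88 (1983).

\bibitem{CWY} W. Chen, J. Wei, S. Yan, Infinitely many solutions for the Schr\"odinger equations in $\R^N$ with critical growth, \emph{J. Differential Equations} 252 (2012).

\bibitem{CMY} J.-H. Cheng, A. Malchiodi, P. Yang, On the Sobolev quotient of three-dimensional CR manifolds, \emph{Rev. Mat. Iberoam.} 39 (2023).

\bibitem{CL} F. Cohen, E. Lusk, Configuration-like spaces and the Borsuk-Ulam theorem, \emph{Proc. Amer. Math. Soc.} 56 (1976).

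\bibitem{FGMT} R. Frank, M. d. M. Gonz\'alez, D. Monticelli, J. Tan, An extension problem for the CR fractional Laplacian, \emph{Adv. Math.} 270 (2015).

\bibitem{FL} R. Frank, E. Lieb, Sharp constants in several inequalities on the Heisenberg group, \emph{Ann. of Math.} 176 (2012).

\bibitem{Ga} N. Gamara, The CR Yamabe conjecture: the case $n=1$, \emph{J. Eur. Math. Soc.} 3 (2001).

\bibitem{GY} N. Gamara, R. Yacoub, CR Yamabe conjecture: the conformally flat case, \emph{Pacific J. Math.} 201 (2001).

\bibitem{GQ} M. d. M. Gonz\'alez, J. Qing, Fractional conformal Laplacians and fractional Yamabe problems, \emph{Anal. PDE} 6 (2013).

\bibitem{GG} A. R. Gover, C. R. Graham, CR invariant powers of the sub-Laplacian, \emph{J. Reine Angew. Math.} 583 (2005).

\bibitem{GMM} C. Guidi, A. Maalaoui, V. Martino, Palais-Smale sequences for the fractional CR Yamabe functional and multiplicity results, arXiv preprint, January 2018.

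\bibitem{GS} C. Guillarmou, A. S\'a Barreto, Scattering and inverse scattering on ACH manifolds, \emph{J. Reine Angew. Math.} 622 (2008).

\bibitem{HPT} P. Hislop, P. Perry, S.-H. Tang, CR-invariants and the scattering operator for complex manifolds with boundary, \emph{Anal. PDE} 1 (2008).

\bibitem{JL1} D. Jerison, J. M. Lee, The Yamabe problem on CR manifolds, \emph{J. Differential Geom.} 25 (1987).

\bibitem{JL2} D. Jerison, J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem{JL3} D. Jerison, J. M. Lee, Intrinsic CR normal coordinates and the CR Yamabe problem, \emph{J. Differential Geom.} 29 (1989).

\bibitem{KHA} R. Karasev, A. Hubard, B. Aronov, Convex equipartitions: the spicy chicken theorem, \emph{Geom. Dedicata} 170 (2014).

\bibitem{LZ} Y. Liao, N. Zhou, Global classification and asymptotics for the CR Yamabe equation with an isolated singularity, arXiv:2612.26787.

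\bibitem{LW} C. Liu, Y. Wang, Existence results for the fractional Q-curvature problem on three dimensional CR sphere, arXiv:1612.04015.

\bibitem{NSS} C. B. Ndiaye, Y. Sire, L. Sun, Uniformization theorems: between Yamabe and Paneitz, arXiv:1911.02680.

\bibitem{Po} R. Ponge, Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds, \emph{Mem. Amer. Math. Soc.} 194 (2008).

\bibitem{PV} J. Prajapat, A. S. Varghese, Symmetry and classification of solutions to an integral equation in the Heisenberg group $\mathbb H^n$, \emph{Math. Ann.} (2025).

\bibitem{Ru} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.

\end{thebibliography}

\end{document}
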